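# Arithmetic lattices with few generators, and a conjecture of Gromov

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple Lie group of real rank one. We prove that every arithmetic lattice in $G$ generated by $k$ elements is contained in a lattice of covolume at most $k^C$, where $C$ depends only on $G$. Torsion and cusps are allowed. We also prove Gromov's conjecture that a $k$-generated group acting on a $\delta$-hyperbolic space with displacement at least $C\delta\log(2k)$ is free.

## 1. Introduction

Cheetham-West, Lee and Miller [CLM] proved a conjecture of Bowditch, Maclachlan and Reid [BMR]: closed arithmetic hyperbolic surface bundles with fibre of genus $g$ fall into finitely many cyclic commensurability classes. They bound the number of classes by $\exp(g^{3+o(1)})$. The fundamental group of such a bundle has $2g+1$ generators. We show that the number of generators alone controls the commensurability class, with a polynomial bound, in every rank one geometry.

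Let $G$ be the identity component of the isometry group of a real, complex, quaternionic or octonionic hyperbolic space.

**Theorem A.** *There is $C=C(G)$ such that every arithmetic lattice $\Gamma<G$ generated by $k\ge2$ elements is contained in a lattice of covolume at most $k^C$. Moreover, the adjoint trace field of $\Gamma$ has degree at most $C\log k$ and absolute discriminant at most $k^C$.*

For $V\geq 2$ and $\epsilon>0$, there are at most $\exp(C_\epsilon(\log V)^{1+\epsilon})$ conjugacy classes of maximal arithmetic lattices of covolume at most $V$ [Be]. Also, the minimal number of generators of a lattice satisfies $\operatorname{rank}\Gamma\le C\operatorname{covol}\Gamma$ [BGLS]. Theorem A therefore gives the following.

**Corollary.**

1. *The $k$-generated arithmetic lattices of $G$ lie in at most $\exp(C_\epsilon(\log k)^{1+\epsilon})$ commensurability classes, up to conjugacy.*
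2. *Every maximal arithmetic lattice of $G$ satisfies*
$$(\operatorname{covol}\Gamma)^{1/C}\le\operatorname{rank}\Gamma\le C\operatorname{covol}\Gamma .$$
3. *A closed orientable arithmetic hyperbolic 3-manifold with a fibre or Heegaard surface of genus $g$ covers an orbifold of volume at most $g^C$.*

By (2), the covolume bound is optimal apart from the value of $C$. The covolume of $\Gamma$ itself cannot be bounded, because of cyclic covers of bundles. The theorem fails in higher rank, where every irreducible non-uniform lattice has a 3-generated subgroup of finite index [SV].

The geometric part of the proof uses no arithmetic, and it gives a second theorem.

**Theorem B.** *Let $\Gamma$ act by isometries on a geodesic $\delta$-hyperbolic space $X$, with $\delta>0$. Suppose that*
$$d(x,\gamma x)>1000\,\delta\log_2(2k)\qquad\text{for all }x\in X,\ \gamma\ne1 .$$
*Then every $k$-generated subgroup of $\Gamma$ is free.*

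In particular, the rank of the fundamental group of a closed manifold of curvature at most $-1$ is at least exponential in its systole. Surfaces with logarithmic systole [BuS] show that the order $\log k$ is optimal.

**Theorem C.** *If a torsion-free arithmetic lattice in $G$ has trace field of degree at least $C\log(2k)$, where $C=C(G)$, then all its $k$-generated subgroups are free.*

### Previous results

Biringer and Souto [BiS] described hyperbolic 3-manifolds of bounded rank under a lower bound on the injectivity radius. For closed arithmetic manifolds, a universal lower bound is the short geodesic conjecture. Agol [Ag] announced the finiteness of 2-generator arithmetic Kleinian groups, assuming Salem's conjecture.

The unconditional result of [CLM] rests on the arithmetic Margulis lemma of Frączyk, Hurtado and Raimbault [FHR]. Zevenbergen [Z] has since used that lemma to prove finiteness theorems for arithmetic hyperbolic manifolds of bounded rank. These reprove the main result of [CLM] and show, for example, that only finitely many closed arithmetic 3-manifolds have rank at most 3. I have seen only excerpts of [Z], and I claim no priority for qualitative finiteness for real hyperbolic manifolds. What is new in Theorem A is the polynomial bound and its validity for all arithmetic lattices in all rank one groups.

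Gromov stated a logarithmic bound as in Theorem B in [G1, 5.3.A]. He later posed it as a conjecture, noting that it was open even for hyperbolic 3-manifolds [G2, §2.4]. Arzhantseva [Ar] and Kapovich and Weidmann [KW1] proved freeness with some function of $k$ in place of the logarithm. The best general bound I know has order $k\log k$; Avramidi and Delzant [AD] prove it even for ideals in group algebras. The conjecture was known for certain towers of 3-manifolds [BD].

### Method

Section 2 shows that a connected set which is locally a union of $M$ convex sets is $O(\log M)$-quasiconvex. Section 3 combines this with minimal carrier graphs, in the tradition of [W, KW2, BiS]. The result is that a thin part which is locally simple must be coarsely dense, unless the group needs many generators. We apply this first to the usual thin part, to control the trace field. We then apply it to a thin part defined by heights of rational subspaces, to control the bad primes.

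## 2. Sparse connected sets are quasiconvex

Write $(x|y)_z=\frac12(d(z,x)+d(z,y)-d(x,y))$. A space is $\delta$-hyperbolic if $(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta$ for all $x,y,z,w$. We rescale so that $\delta=1$, and assume $X$ is geodesic. We use the standard consequences that triangles are 3-slim and that
$$(x_0|x_n)_z\ge\min_i(x_i|x_{i+1})_z-\lceil\log_2n\rceil,\qquad (x|y)_z\ge d(z,[x,y])-2. \tag{1}$$

A set is *convex* if any two of its points are joined by some geodesic inside it. It is *$\rho$-quasiconvex* if every geodesic with endpoints in it stays within distance $\rho$ of it. A *chain* is a finite sequence whose consecutive points are at distance at most 1. Balls are closed.

**Lemma 1.** *Let $P_1,\dots,P_M$ be convex sets at distance at least $t$ from $z$. Let $x_0,\dots,x_n$ be a chain. Suppose that for each $i$ there is $y_i\in\bigcup_j P_j$ with $(x_i|y_i)_z\ge t$. Then $(x_0|x_n)_z\ge t-\log_2M-5$.*

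*Proof.* We have $d(z,x_i)\ge t$, so $(x_i|x_{i+1})_z\ge t-1$. Two points of one $P_j$ have product at least $t-2$.

Assign to each index $i$ a set containing $y_i$. Starting with $i=0$, let $i'$ be the last index assigned the same set as $i$. Travel along $x_i,y_i,y_{i'},x_{i'},x_{i'+1}$, and repeat from $i'+1$, stopping on reaching $x_n$. No set is used twice, so there are at most $4M$ steps. Now apply (1). ∎

**Lemma 2.** *Let $S$ be a path-connected union of convex sets, called pieces, and let $\rho=\log_2M+6$. Suppose that $B(z,6\rho)$ meets at most $M$ pieces whenever $\rho<d(z,S)\le\rho+3$. Then $S$ is $\rho$-quasiconvex.*

*Proof.* Otherwise choose a chain $x_0,\dots,x_n$ in $S$, with $n$ minimal, such that some geodesic $[x_0,x_n]$ contains a point $z$ with $d(z,S)>\rho$. For $i<n$, all geodesics $[x_0,x_i]$ lie within $\rho$ of $S$. By slimness, $[x_0,x_n]$ lies within $\rho+3$ of $S$, and hence every $[z,x_i]$ lies within $\rho+6$ of $S$.

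If $d(z,x_i)\le2\rho+7$, put $y_i=x_i$. Otherwise let $w\in[z,x_i]$ be at distance $2\rho+7$ from $z$, and choose $y_i\in S$ within $\rho+7$ of $w$. In both cases $(x_i|y_i)_z\ge\rho$ and $d(z,y_i)\le3\rho+14\le6\rho$.

Apply Lemma 1 to the pieces meeting $B(z,6\rho)$, with $t=\rho$. It gives $0=(x_0|x_n)_z\ge1$, a contradiction. ∎

## 3. A free product theorem

Let $\Gamma$ act on $X$ by isometries. An *$(m,R)$-family*, where $m\geq1$, is a $\Gamma$-invariant, locally finite family of closed convex sets whose union $U$ has the following properties. For every $x\notin U$:

- $d(x,\gamma x)>R$ for all $\gamma\ne1$;
- $B(x,R)$ meets at most $m$ members of the family.

The members may intersect one another, and the family may be empty.

Throughout this section, $\Gamma$ is generated by $k$ elements and has an $(m,R)$-family with
$$R\ge1000\log_2(2km). \tag{2}$$
Put $M=m+6k^2$ and $\rho=\log_2M+6$. Then $\rho>8$ and $R\ge100\rho$.

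Call a geodesic segment *short* if its length is at most $10\rho$. An *admissible set* is the union of $U$ with the $\Gamma$-translates of at most $6k^2$ short segments. Its *pieces* are these translates and the members of the family. A *component* is the union of a class of pieces under the equivalence relation generated by intersection.

If $x\notin U$, then $B(x,R/4)$ meets at most one translate of each short segment, because $R/2+10\rho\le R$. Hence
$$B(x,R/4)\text{ meets at most }M\text{ pieces whenever }x\notin U. \tag{3}$$

**Lemma 3.** *Every component $S$ of an admissible set is $\rho$-quasiconvex. If $\gamma\ne1$ preserves $S$ and $z\notin S$, then $d(z,\gamma z)\ge R/4$.*

*Proof.* A geodesic from a point of $S$ to a point $z\notin S$ contains a point outside $U$. Otherwise it would be covered by finitely many closed pieces, and connectedness would give $z\in S$.

So if $\rho<d(z,S)\le\rho+3$, there is $x\notin U$ within $\rho+4$ of $z$. Then $B(z,6\rho)\subset B(x,R/4)$, and the first claim follows from (3) and Lemma 2.

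For the second claim, choose $y\in S$ with $d(z,y)\le d(z,S)+1$, and choose $x\in[z,y]\setminus U$. Put $a=d(z,x)$ and $s=d(z,\gamma z)$. Then
$$(x|y)_z=a,\qquad (y|\gamma y)_z\ge a-\rho-3,\qquad(\gamma y|\gamma x)_z\ge a-s,$$
where the middle inequality uses quasiconvexity. By (1), $(x|\gamma x)_z\ge a-s-\rho-5$. Since $d(z,\gamma x)\le a+s$, we get
$$R<d(x,\gamma x)\le3s+2\rho+10 .$$
Thus $s\ge R/4$. ∎

**Proposition 4.** *There is an admissible set such that $\Gamma=A_1*\dots*A_p*F_q$, where $F_q$ is free and each $A_i$ is the stabilizer of a component.*

*Proof.* A *system* consists of an admissible set built from $j$ segments, components $S_1,\dots,S_p$ with stabilizers $A_1,\dots,A_p$, and a surjection
$$\phi:\widehat\Gamma=A_1*\dots*A_p*F_q\longrightarrow\Gamma$$
which is the inclusion on each $A_i$. We require
$$p+q\le k,\qquad j\le3k(2k-p-2q).$$
There is a system with $p=j=0$ and $q=k$. Choose one with $p+2q$ minimal. We show that $\phi$ is injective.

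**Step 1: a nearly minimal tree.** Consider simplicial trees $T$ on which $\widehat\Gamma$ acts without inversions, with finite quotient and trivial edge stabilizers. We require vertices $v_1,\dots,v_p$, in distinct orbits, with stabilizers $A_1,\dots,A_p$. Their translates are *special*. All other vertices are *ordinary* and must have trivial stabilizer. Such trees exist by Bass–Serre theory, and their quotient graphs have first Betti number $q$.

A *realization* of $T$ assigns, $\phi$-equivariantly, a point of $X$ to each ordinary vertex and a geodesic segment to each edge. An edge leaving an ordinary vertex starts at the assigned point. An edge leaving $gv_i$ starts anywhere in $\phi(g)S_i$. For a subtree $Q$, let $|Q|\subset X$ be the union of the points, segments and components assigned to its vertices and edges.

The length of a realization is the sum of the segment lengths over the edge orbits. Choose $T$ and a realization whose length is within 1 of the infimum over all trees and realizations.

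Deleting ordinary vertices of valence one, and straightening at those of valence two, does not increase length. So we may assume that ordinary vertices have valence at least three, or that the quotient is a single loop. Counting Euler characteristic then gives at most $3k$ edge orbits.

Let $e$ be an oriented edge of length $\ell(e)$, with first half $e^-$ and with midpoint mapped to $z$. Let $Q$ be a subtree of the barycentric subdivision which contains the initial vertex of $e$ and no translate of $e^-$. Then
$$d(z,|Q|)\ge\ell(e)/2-1. \tag{4}$$
Indeed, given $y\in|Q|$, slide the initial end of $e^-$ equivariantly through $Q$ to the position of $y$, subdividing an edge if necessary. Sliding an edge along edges of other orbits preserves the class of trees under consideration. Realizing the new edge by $[y,z]$ changes the total length by $d(y,z)-\ell(e)/2$, which must be at least $-1$.

**Step 2: clusters.** Call an edge *long* if its segment is not short. A *cluster* is a component of $T$ with the open long edges removed.

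Suppose that the image of a cluster $Q$ in the quotient graph has $p'$ special vertices and first Betti number $q'$. We claim that $p'+2q'\le1$.

If not, add the $\Gamma$-translates of all short segments of the realization to the admissible set. This increases $j$ by at most $3k$. The set $|Q|$ lies in one component of the new admissible set, and $\phi(\operatorname{Stab}Q)$ preserves that component.

Collapsing the translates of $Q$ shows that $\widehat\Gamma$ is generated by $\operatorname{Stab}Q$, suitable conjugates of the remaining $p-p'$ groups $A_i$, and $q-q'$ further elements. The image of each of these conjugates also preserves a new component. So we obtain a system with parameters $(p-p'+1,\,q-q')$. This lowers $p+2q$ and does not raise $p+q$, contradicting minimality.

Each cluster is therefore of one of two kinds:

- a finite tree with at most $3k$ edges, trivial stabilizer and no special vertex;
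- a tree with exactly one special vertex, formed from the translates of a tree with at most $3k$ edges under the stabilizer of that vertex.

In either case, any two points of $|Q|$ are connected by at most $6k+1$ steps, each inside a single segment or a single component contained in $|Q|$.

**Step 3: long edges diverge.** Let $e\ne e'$ be long edges oriented away from a cluster $Q$. Let $a,a'\in X$ be their initial points and $z,z'\in X$ their midpoints. We claim that
$$(a|z')_z\ge10. \tag{5}$$

By (4), $d(z,|Q|)\ge5\rho-1$. We show that also $d(z,[a',z'])\ge5\rho-1$. If $e'$ is not a translate of $e$ as an oriented edge, this follows from (4) applied to $Q\cup e'^-$.

Suppose instead that $e'=ge$. Then $g\neq1$ preserves $Q$, so it fixes the special vertex of $Q$. Hence $\phi(g)\ne1$ preserves a component contained in $|Q|$, and Lemma 3 gives $d(z,z')\ge R/4$. For $y\in[a',z']$, inequality (4) gives
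$$\ell(e)/2-1\le d(z,a')\le d(z,y)+\ell(e)/2-d(y,z').$$
Therefore $R/4\le d(z,z')\le2d(z,y)+1$, which is more than we need.

Now travel from $a$ to $a'$ through $|Q|$, and then to $z'$, in at most $6k+2$ steps. By Lemma 3, each step has Gromov product at $z$ at least $(5\rho-1)-\rho-2$. Since $\lceil\log_2(6k+2)\rceil\le\rho$, inequality (1) gives $(a|z')_z\ge3\rho-3$. This proves (5).

**Step 4: injectivity.** If there is no long edge, Step 2 shows that $\widehat\Gamma$ is trivial or equals $A_1$, and we are done.

Otherwise let $e$ be a long edge and let $1\ne g\in\widehat\Gamma$. Let $z_1,\dots,z_N\in X$ be the midpoints of the successive long edges on the path from $e$ to $ge$. Then $N\ge2$ and $z_N=\phi(g)z_1$.

By (5), $d(z_i,z_{i+1})\ge10$. For $1<i<N$, the two ends of the segment through $z_i$ have product zero at $z_i$. Applying (5) on both sides, and then (1), gives $(z_{i-1}|z_{i+1})_{z_i}\le2$.

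It follows by induction that $(z_1|z_{i+1})_{z_i}\le3$. Indeed, the previous case gives $(z_1|z_{i-1})_{z_i}\ge7$, and hyperbolicity gives
$$2\ge\min\{7,(z_1|z_{i+1})_{z_i}\}-1 .$$
So $d(z_1,z_i)$ increases by at least 4 at each step. Hence $z_N\ne z_1$ and $\phi(g)\ne1$. ∎

**Proposition 5.** *If $\Gamma$ is one-ended, it preserves a component $S$ of an admissible set. Let $x,y\in S$ and $z\in[x,y]$, and suppose that $B(z,R/4)$ misses $U$. Then every path in $S$ from $x$ to $y$ meets $B(z,R/4)$.*

*Proof.* A one-ended group is neither cyclic nor a nontrivial free product. So the first statement follows from Proposition 4.

Suppose that some path avoids the ball, and take a chain $x=x_0,\dots,x_n=y$ along it. Each $[z,x_i]$ lies within $\rho+3$ of $S$. Choose $y_i\in S$ within $2\rho$ of the point of $[z,x_i]$ at distance $13\rho$ from $z$. Then $(x_i|y_i)_z\ge11\rho$.

A piece containing $y_i$ meets $B(z,R/4)$, so it is a short segment. It therefore has distance at least $\rho$ from $z$. By (3) there are at most $M$ such pieces. Lemma 1 now gives $0=(x|y)_z\ge1$, a contradiction. ∎

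**Proposition 6.** *Let $X$ be a rank one symmetric space. Let $\Gamma$ be a discrete, one-ended, $k$-generated group of isometries with an $(m,R)$-family satisfying (2). Then every geodesic joining two limit points of $\Gamma$ lies within $R$ of $U$. In particular, if $\Gamma$ is a lattice, every point of $X$ is within $R$ of $U$.*

*Proof.* Suppose that $z_0$ lies on such a geodesic and that $B(z_0,R)$ misses $U$. Take $S$ from Proposition 5 and $o\in S$. Extend the orbit map of $o$ to an equivariant map from a Cayley graph of $\Gamma$ into $S$.

Only finitely many edges have images meeting $B(z_0,R)$. Since $\Gamma$ is one-ended, all but finitely many orbit points are joined to one another in $S\setminus B(z_0,R)$. Two of them, close to the given limit points, span a geodesic passing within 1 of $z_0$. This contradicts Proposition 5. ∎

## 4. Proof of Theorem B

Rescale so that $\delta=1$. A finite group of isometries moves a quasi-centre of an orbit by at most 10, so $\Gamma$ is torsion-free.

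By the theorems of Grushko and Stallings, a $k$-generated subgroup that is not free has a one-ended, $k$-generated free factor. Replace $\Gamma$ by this factor. The empty family is a $(1,R)$-family for $R=1000\log_2(2k)$. Let $S$ be the invariant component given by Proposition 5, and fix $o\in S$.

Every ball contains only finitely many points $\gamma o$. To see this, note that by quasiconvexity each point of $S\cap B(o,r)$ is reached from $o$ by at most $r+1$ jumps in $S$, each of length at most $2\rho+3$. By (3), each piece is within $2\rho+3$ of at most $M$ pieces. So finitely many pieces meet $B(o,r)$, and each contains at most one orbit point.

Since $S$ consists of finitely many orbits of segments, it lies within a bounded distance $b$ of $\Gamma o$. Take a very long geodesic between orbit points, and translate it so that its midpoint $z$ is within $b+\rho+1$ of $o$.

As in Proposition 6, one-endedness shows that its endpoints are joined in $S$ outside $B(o,b+\rho+1+R)$, provided the geodesic is long enough. This contradicts Proposition 5. ∎

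## 5. Growth and the degree of the trace field

From now on $X=G/K$, scaled to be 1-hyperbolic, with base point $o$ fixed by $K$. The letters $c$ and $C$ denote positive constants that depend only on $G$ and may change from line to line. Lattices in $G$ are one-ended when $\dim X\ge3$.

Let $W$ be a finite-dimensional real representation of $G$. Give it a $K$-invariant Euclidean norm $|\cdot|_o$ for which the transvections through $o$ are symmetric, and set $|w|_{go}=|g^{-1}w|_o$. Along a geodesic, $|w|_x^2$ is a sum of exponentials with nonnegative coefficients. So for $w\neq0$ the function $x\mapsto\log|w|_x$ is convex, and it is Lipschitz uniformly in $w$.

The next lemma is a form of a familiar expansion estimate; compare [EM].

**Lemma 7.** *Let $\mathcal W\subset W$ be a closed $G$-invariant cone with no nonzero fixed vector. For any $w_1,\dots,w_m\in\mathcal W$, $x\in X$ and $t\ge0$, there is $y$ with $d(x,y)=t$ and*
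$$|w_i|_y\ge(2m)^{-C}e^{ct}|w_i|_x\qquad\text{for all }i.$$
*The constants may depend on $\mathcal W$.*

*Proof.* We may assume $x=o$ and $|w_i|_o=1$. Let $a_t$ be a unit speed group of transvections through $o$, and let $\Pi$ be the orthogonal projection onto its expanding subspace. For a unit vector $w\in\mathcal W$, define $f_w(\theta)=|\Pi\theta w|_o^2$ for $\theta\in K$.

If $f_w$ vanished identically, the decomposition $G=K\{a_t:t\ge0\}K$ would make the orbit $Gw$ bounded. Then $w$ would be fixed, since $G$ is connected, simple and noncompact. So by compactness $\max f_w\ge c$.

Write $K$ as a product of finitely many circle subgroups. Then $f_w$ becomes a trigonometric polynomial of bounded degree on a torus. By the Remez inequality, the set $\{f_w\le\epsilon\}$ has measure at most $C\epsilon^c$. Hence some $\theta$ satisfies $f_{w_i}(\theta)\ge(2m)^{-C}$ for all $i$. Take $y=\theta^{-1}a_{-t}o$. ∎

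For a lattice $\Gamma$, put
$$N(r)=\sup_{x\in X}\#\{\gamma\in\Gamma:d(x,\gamma x)\le r\}.$$

**Proposition 8.** *Every one-ended, $k$-generated lattice in $G$ satisfies $N(r)\ge ce^{cr}/k$ for all $r>0$.*

*Proof.* We may assume that $m=N(r)$ is finite. Put $R=\eta r$, where $\eta\le1/6$ is a small constant. If (2) fails, the conclusion follows, so assume (2).

The sets $\{x:d(x,\gamma x)\le R\}$, for $\gamma\ne1$, form an $(m,R)$-family. By Proposition 6, every point of $X$ is moved at most $3R$ by some $\gamma\ne1$.

Let $\mathfrak g$ be the Lie algebra of $G$. Let $W$ be $\operatorname{End}_{\mathbb R}(\mathfrak g)$, with the conjugation action, modulo its fixed vectors. Let $w_g\in W$ be the class of $\operatorname{Ad}g$. It vanishes only for $g=1$, it tends to infinity with $g$, and it satisfies $|w_g|_y\le Ce^{Cd(y,gy)}$.

By the Kazhdan–Margulis theorem, some conjugate of $\Gamma$ meets a fixed identity neighbourhood trivially. So there is $x\in X$ with $|w_\gamma|_x\ge c$ for all $\gamma\ne1$.

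Apply Lemma 7, with $t=r/4$, to the vectors $w_\gamma$ for which $d(x,\gamma x)\le r$. The resulting point $y$ is moved at most $3R$ by some $\gamma\ne1$. This element has $d(x,\gamma x)\le r$, so
$$c(2m)^{-C}e^{cr}\le|w_\gamma|_y\le Ce^{C\eta r}.$$
For small $\eta$ this gives $m\ge ce^{cr}$. ∎

### Arithmetic notation

Let $\mathbb K=\mathbb C$ if $X$ is real hyperbolic 3-space, and $\mathbb K=\mathbb R$ otherwise. Regard $\mathfrak g$ as a Lie algebra over $\mathbb K$. An arithmetic lattice $\Gamma$ determines its adjoint trace field $F\subset\mathbb K$ and an $F$-form $\mathfrak g_F$ of $\mathfrak g$, with these standard properties:

- The inclusion $F\subset\mathbb K$ defines a place $v_0$ with completion $\mathbb K$.
- Every other archimedean place $v$ is real, and $\mathfrak g_F\otimes F_v$ is compact.
- $\Gamma$ preserves $\mathfrak g_F$ and an $\mathcal O_F$-lattice in it.

If $\mathbb K=\mathbb C$ and $[F:F\cap\mathbb R]=2$, we restrict scalars, replacing $(\mathbb K,F)$ by $(\mathbb R,F\cap\mathbb R)$. The three properties persist, and $\mathfrak g$ is still simple over $\mathbb K$.

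Put $n=\dim_{\mathbb K}\mathfrak g$ and $D=[F:\mathbb Q]$, and let $\Delta_F$ be the absolute discriminant. If $D>1$, there is a compact place, so $\Gamma$ is cocompact.

**Arithmetic Margulis lemma** [FHR, Theorem 3.1]. *There is $\varepsilon=\varepsilon(G)>0$ such that, for every $x\in X$, the elements of $\Gamma$ with $d(x,\gamma x)\le\varepsilon D$ generate a virtually nilpotent group.*

**Lemma 9.** *If $D>1$, then $N(\varepsilon D)\le CD^C$. Consequently, if $\dim X\ge3$ and $\Gamma$ is generated by $k\geq2$ elements, then $D\le C\log k$.*

*Proof.* The eigenvalues of $\operatorname{Ad}\gamma$ are algebraic integers of degree at most $nD$. There are at most $CD^4$ roots of unity of such degree. By Jordan's theorem, finite subgroups of $\Gamma$ therefore have order at most $CD^{4n}$.

If $\gamma$ has translation length $\ell>0$, its largest eigenvalue has Mahler measure in $(1,e^{C\ell}]$. Dobrowolski's bound [Do] gives, in particular, $\ell\ge c/D$.

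A virtually nilpotent subgroup of the cocompact lattice $\Gamma$ is finite or preserves a geodesic. In the second case it acts on the geodesic with finite kernel, and its translations have length at least $c/D$. Projection to the geodesic does not increase displacement. This proves the first claim. The second follows from Proposition 8 with $r=\varepsilon D$. ∎

**Proof of Theorem C.** If the theorem fails, $\Gamma$ contains a one-ended, $k$-generated subgroup $H$, as in Section 4. Put $R=\varepsilon D/4$. The sets $\{x:d(x,\gamma x)\le R\}$, for $1\ne\gamma\in H$, form a $(CD^C,R)$-family by Lemma 9. Our assumption on $D$ gives (2).

By Proposition 6, each point on a geodesic joining limit points of $H$ is moved at most $3R$ by a nontrivial element of $H$. By the arithmetic Margulis lemma, the elements obtained at points at most $R/2$ apart have the same axis. So they all have the same axis.

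Their translation lengths are bounded below, so the geodesic stays a bounded distance from this axis and must equal it. But there are only countably many axes, whereas the non-elementary group $H$ has an uncountable limit set. ∎

## 6. The discriminant of the trace field

Bounding $\Delta_F$ by the discriminant of a single trace would give only $k^{C\log k}$. To get a polynomial bound we use many traces at once. Steps 1 and 2 below adapt sum–product arguments from [EdM, BKT, GKZ].

**Lemma 10.** *Let $0<\sigma\le1$, $D\ge2$ and $H\ge e^D$. Suppose that $E\subset\mathcal O_F$ has at least $H^\sigma$ elements, and that each $t\in E$ satisfies*
$$|t|\le H,\qquad|t|_v\le\tfrac12\quad\text{for all archimedean }v\ne v_0.$$
*Suppose that $E$ contains an element $\beta$ with $|\beta|\ge2$, which is non-real if $\mathbb K=\mathbb C$. Then $\Delta_F\le H^{O(1)}$, with a constant depending only on $\sigma$.*

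*Proof.* Taking norms to $\mathbb Q$ shows that distinct elements of $E$ differ by at least 1 in absolute value.

Call $t\in\mathcal O_F$ *small* if $|t|\le H^{O(1)}$ and $|t|_v=O(1)$ for $v\ne v_0$. Sums and products of boundedly many small elements are small, with larger constants.

If $\mathbb K=\mathbb R$, put $\omega=0$ and $\|z\|=|z|$. If $\mathbb K=\mathbb C$, choose $\omega\in E$ maximizing $|\operatorname{Im}\omega|$, and put
$$\|z\|=|z|+|\operatorname{Im}z|/|\operatorname{Im}\omega|.$$
This norm allows for the possibility that $E$ lies very close to the real axis. In both cases, for $t\in E$ and $j\in\mathbb Z$,
$$\|zw\|\le\|z\|\|w\|,\quad \|z^{-1}\|=\frac{\|z\|}{|z|^2},\quad \|t\|\le2H,\quad\|\beta^j\|\le(1+|j|)|\beta|^j .$$

Use real coordinates on $\mathbb K$ given by the basis $1$, respectively $1,\omega$. The coordinate norm agrees with $\|\cdot\|$ up to factors $H^{O(1)}$. Let $P=[0,1]+[0,1]\omega$, which is the unit interval or unit square in these coordinates.

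**Step 1: for each fixed $b\geq1$, every point of $P$ is within $H^{-b}$ of a quotient of small elements.** In this step distances refer to $\|\cdot\|$, and constants may depend on $b$.

Put $\eta=H^{-b}/2$. For a finite set $A\subset F$, let
$$Q(A)=\Big\{\frac{a-a'}{t-t'}:a,a'\in A,\ \ t,t'\in E,\ t\ne t'\Big\}.$$
Start with $A=\{0\}$. Consider the points $\xi=(q+e)/2$, where $q\in Q(A)$, $\|q\|\le2\operatorname{diam}P$ and $e\in\{0,1,\omega,1+\omega\}$. If one of them is at distance more than $\eta$ from $Q(A)$, replace $A$ by $A+\xi E$, and repeat.

For $t\ne t'$ we have $\|(t-t')^{-1}\|\le4H$, so the choice of $\xi$ gives
$$\|a-a'+\xi(t-t')\|\ge\eta/(4H).$$
Thus $A$ remains $\eta/(4H)$-separated, and its size is multiplied by $\#E$ at each replacement. After $j$ replacements it has at least $H^{\sigma j}$ points in a ball of radius $jH^{O(1)}$. So the process stops after $O(1)$ replacements, and then $Q(A)$ consists of quotients of small elements.

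Let $\theta$ be the largest distance from a point of $P$ to the final set $Q(A)$. Every $z\in P$ equals $(z'+e)/2$ for some $z'\in P$ and some $e$ as above. Since $0\in Q(A)$, the point of $Q(A)$ nearest to $z'$ has norm at most $2\operatorname{diam}P$. The stopping condition gives $\theta\le\theta/2+\eta$. Hence $\theta\le H^{-b}$.

**Step 2: a common denominator.** We show that there are $0<\varrho\le1$, a small element $q\ne0$ and a finite set $\mathcal D$ of small elements such that the ball $\mathcal B=\{\|z\|\le\varrho\}$ satisfies
$$\mathcal B\subset q^{-1}\mathcal D+\beta^{-1}\mathcal B. \tag{6}$$

Choose a power $\tau$ of $\beta$ with $10H\le|\tau|\le10H^2\le H^4$. Let
$$Y=\sum_{i=1}^Jt_i\tau^{-i},$$
where the $t_i$ are independent and uniform in $E$. Until we fix $J$, all constants are independent of $J$. We have $\|Y\|=O(H)$.

Let $Y'$ be an independent copy of $Y$. If their digits first differ in position $i$, then $|Y-Y'|\ge|\tau|^{-i}/2$. It follows that
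$$\mathbb P(|Y-Y'|<s)\le2Hs^{\sigma/4}\qquad\text{for }s\ge H^{-J}. \tag{7}$$

For a frequency $u$ in our coordinates, put $\Phi_\xi(u)=\mathbb E\,e^{2\pi i\,u\cdot(\xi Y)}$. Then
$$\int_P|\Phi_\xi(u)|^2\,d\xi=\mathbb E\int_Pe^{2\pi i\,u\cdot(\xi(Y-Y'))}\,d\xi .$$
For $z=Y-Y'\neq0$, the formula for $\|z^{-1}\|$ shows that the linear form $\xi\mapsto u\cdot(\xi z)$ has norm at least $H^{-O(1)}|z|^2|u|$. So the inner integral has absolute value at most $H^{O(1)}/(|z|^2|u|)$. Using (7) with $s=|u|^{-1/4}$, and then Cauchy–Schwarz, we get
$$\int_P|\Phi_\xi(u)|\,d\xi\le H^{O(1)}(1+|u|)^{-\sigma/32}\qquad\text{for }|u|\le H^{2J}.$$
Put $l=\lceil128/\sigma\rceil$. Averaging over $P^l$, we find $\xi_1,\dots,\xi_l\in P$ with
$$\int_{|u|\le H^{2J}}(1+|u|)\prod_{i=1}^l|\Phi_{\xi_i}(u)|\,du\le H^{O(1)}. \tag{8}$$

Let $\mu$ be the law of $\sum\xi_iY_i$, where the $Y_i$ are independent copies of $Y$. Fix a nonnegative Schwartz function of integral 1 whose Fourier transform is supported in the unit ball. Rescale it to width $H^{-2J}$, keeping its integral, and let $g$ be its convolution with $\mu$.

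By (8), $g$ is $H^{O(1)}$-Lipschitz. It has mass at least $1/2$ on a ball of radius $H^{O(1)}$. So $g\ge H^{-O(1)}$ on some $\|\cdot\|$-ball of radius $\varrho=H^{-O(1)}$.

On the other hand, Schwartz decay gives $g=O(H^{-J})$ at coordinate distance at least $H^{-J}$ from $\operatorname{supp}\mu$. So for large $J$, every point of that ball is within $H^{O(1)-J}$ of $\operatorname{supp}\mu$.

Fix $J=O(1)$ so large that every point of $\mathcal B$ is within $\varrho/(2\|\beta\|)$ of $\operatorname{supp}\mu-\operatorname{supp}\mu$. By Step 1, we can replace the $\xi_i$ by quotients of small elements while moving this difference set by at most $\varrho/(2\|\beta\|)$. Let $q$ be $\tau^J$ times the product of their $l$ denominators. The new difference set has the form $q^{-1}\mathcal D$ with $\mathcal D$ consisting of small elements, and (6) follows.

**Step 3: digit expansions.** Iterating (6) gives
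$$q\beta^j\mathcal B\subset\beta^j\mathcal D+\dots+\beta\mathcal D+q\mathcal B .$$
The sets on the left exhaust $\mathbb K$, and $|\beta|_v\le1/2$ for $v\ne v_0$. So every point of $\mathbb K$ is within $H^{O(1)}$, in absolute value, of some $t\in\mathcal O_F$ with $|t|_v=O(1)$ for all $v\ne v_0$.

By strong approximation, $\mathcal O_F$ is dense in the product of the archimedean completions other than $\mathbb K$. Given a point of $F\otimes\mathbb R$, first subtract an integer to make those coordinates at most 1, and then subtract a suitable $t$ as above. This shows that a box of volume $H^{O(1)}O(1)^D=H^{O(1)}$ maps onto $(F\otimes\mathbb R)/\mathcal O_F$. That torus has volume at least $\sqrt{\Delta_F}/2$. ∎

For the rest of the paper, $\Gamma$ is an arithmetic lattice generated by $k\ge2$ elements. Until Section 8 we assume $\dim X\ge3$.

**Proposition 11.** $\Delta_F\le k^C$.

*Proof.* We may assume $D>1$. Let $r$ be a large constant multiple of $\log k$. By Proposition 8, there is a set $\Sigma\subset\Gamma$ of at least $e^{cr}$ elements, all moving one point by at most $r$.

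Let $b^*$ denote the adjoint of $b\in\operatorname{End}(\mathfrak g_F)$ for the Killing form. The form $\operatorname{tr}(ab^*)$ is positive definite at a compact place. So it is nondegenerate on the $F$-span of $\operatorname{Ad}\Sigma$. Choose a basis $\operatorname{Ad}\gamma_i$ of this span with $\gamma_i\in\Sigma$. Each $\gamma\in\Sigma$ is then determined by the at most $n^2$ numbers $\operatorname{tr}\operatorname{Ad}(\gamma\gamma_i^{-1})$.

Hence there are at least $e^{cr/n^2}$ distinct traces $t\in\mathcal O_F$ with $|t|\le e^{Cr}$ and $|t|_v\le n$ for $v\ne v_0$. Divide the range of the coordinates $v\neq v_0$ into at most $(4n)^D$ cubes of side $1/2$. Take the traces in the fullest cube, and subtract one of them from all of them.

Since $D\le C\log k$, this gives a set $E$ as in Lemma 10, with $H=e^{Cr}$ and with $\sigma$ depending only on $G$. As $E$ is large and 1-separated, it contains an element $\beta$ with $|\beta|\ge2$.

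Suppose that $\mathbb K=\mathbb C$ and $\beta$ is real. Then exactly two embeddings of $F$ send $\beta$ to $\beta$, so $[F:\mathbb Q(\beta)]=2$. Our restriction of scalars excluded this case. So Lemma 10 applies. ∎

## 7. An invariant lattice of small discriminant

Let $\langle\cdot,\cdot\rangle$ be the Killing form. Define a conjugation-equivariant map $\pi:\Gamma\to\mathfrak g_F$ by
$$\langle\pi(\gamma),Y\rangle=\operatorname{tr}(\operatorname{Ad}\gamma\circ\operatorname{ad}Y).$$

**Lemma 12.** *If $\gamma\in\Gamma$ has infinite order, then $\pi(\gamma^j)\ne0$ for some $1\le j\le n$.*

*Proof.* Otherwise, by Cayley–Hamilton, $\operatorname{tr}(p(\operatorname{Ad}\gamma)\operatorname{ad}Y)=0$ for all polynomials $p$ and all $Y$. Since $\gamma$ is not elliptic, the hyperbolic or the unipotent part of its Jordan decomposition is $\exp Z$ for some $Z\ne0$. The operator $\operatorname{ad}Z$ is a polynomial in $\operatorname{Ad}\gamma$. So $\langle Z,Y\rangle=0$ for all $Y$, which is impossible. ∎

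Let $N_0$ be the determinant of the Killing form on a Chevalley lattice of the type of $\mathfrak g_F$. Let $L$ be the $\mathcal O_F$-span of $N_0\pi(\Gamma)$. It is finitely generated because $\mathcal O_F[\operatorname{Ad}\Gamma]$ is. It is nonzero and $\Gamma$-invariant, so it spans $\mathfrak g_F$ by the Borel density theorem. Moreover,
$$\langle L,L\rangle\subset\mathcal O_F,\qquad\langle[L,L],L\rangle\subset\mathcal O_F. \tag{9}$$

To prove (9), fix a finite place $v$. A bounded subgroup of a connected adjoint semisimple group over $F_v$ preserves a Chevalley lattice over some finite extension of $F_v$ [Se, Proposition 8; La, Lemma 2.4]. Let $\mathfrak L$ be such a lattice for $\Gamma$. By its definition, $\pi(\Gamma)$ lies in the dual of $\mathfrak L$, which is contained in $N_0^{-1}\mathfrak L$. So $L\subset\mathfrak L$, and (9) holds at $v$.

Let $\mathfrak d\subset\mathcal O_F$ be the discriminant ideal of the Killing form on $L$.

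**Proposition 13.** $\operatorname{Nm}\mathfrak d\le k^C$.

*Proof.* **Heights.** Give $\mathfrak g$ the norm $|\cdot|_x$ defined by the Killing form and the Cartan involution at $x$; it is Hermitian if $\mathbb K=\mathbb C$. At the other archimedean places use minus the Killing form. These norms extend to exterior powers.

For an $F$-subspace $V\subset\mathfrak g_F$ of dimension $j\ge1$, write $\bigwedge^j(L\cap V)=\mathfrak aw$, where $\mathfrak a$ is a fractional ideal. Define
$$h_x(V)=[\mathbb K:\mathbb R]\log|w|_x+\sum_{v\mid\infty,\ v\ne v_0}\log|w|_v+\log\operatorname{Nm}\mathfrak a ,$$
and put $h_x(0)=0$. This is the normalized logarithmic covolume of $L\cap V$.

We use two standard facts [Gr]. For fixed $x$, only finitely many $V$ have height below a given bound. Also,
$$h_x(V+W)+h_x(V\cap W)\le h_x(V)+h_x(W).$$
Each function $x\mapsto h_x(V)$ is convex and $\kappa$-Lipschitz, for some $\kappa=\kappa(G)\ge1$. Finally, $h_{\gamma x}(\gamma V)=h_x(V)$ for $\gamma\in\Gamma$, and $h_x(\mathfrak g_F)=\frac12\log\operatorname{Nm}\mathfrak d$.

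**An $(n,R)$-family.** Let $\Gamma_1$ be the kernel of the action of $\Gamma$ on $L/3L$. It is torsion-free by Minkowski's lemma. Its index is at most $3^{Dn^2}\le k^C$ by Lemma 9, so it has $k_1\le k^C$ generators. Let $R$ be a large constant multiple of $\log k$, with $R\ge D$ and $R\ge1000\log_2(2k_1n)$.

Suppose that $1\ne\gamma\in\Gamma_1$ moves $x$ by at most $R$. Lemma 12 gives a nonzero vector $N_0\pi(\gamma^j)\in L$. Its norm is at most $Ce^{CR}$ at $x$, and at most $C$ at each compact place. So the line it spans has height at most $AR$, for a constant $A=A(G)$. We take $A\ge3\kappa$, and define
$$f_x(V)=h_x(V)-AR(\dim V)^2,\qquad\psi(x)=\min_{V\ne0}f_x(V).$$
For distinct subspaces $V,W$ of the same dimension,
$$f_x(V+W)+f_x(V\cap W)\le f_x(V)+f_x(W)-6\kappa R. \tag{10}$$

Consider the closed convex sets $\{x:f_x(V)\le0\}$, for $V\ne0$. They form a locally finite, $\Gamma_1$-invariant family with union $U=\{\psi\le0\}$. We have just seen that $U$ contains every point moved at most $R$ by a nontrivial element of $\Gamma_1$.

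If $x\notin U$, the left side of (10) is nonnegative. If the set belonging to $V$ meets $B(x,R)$, then $f_x(V)\le\kappa R$. By (10), there is at most one such $V$ in each dimension. So we have an $(n,R)$-family, and Proposition 6 gives
$$\psi\le\kappa R\quad\text{on all of }X.$$

**A point where $\psi$ is almost maximal.** Choose $x$ with $\psi(x)>\sup\psi-1$. Call $V\ne0$ *critical* if $f_x(V)\le\psi(x)+2\kappa R$.

There is at most one critical subspace in each dimension. Indeed, for two distinct ones, the right side of (10) would be at most $2\psi(x)-2\kappa R$. The left side is at least $2\psi(x)-\kappa R$, because $f_x(0)=0\ge\psi(x)-\kappa R$.

Suppose that $\mathfrak g_F$ is not critical. The decomposable vectors in $\bigwedge^j\mathfrak g$, for $0<j<n$, form a closed invariant cone. It has no nonzero fixed vector, since $\mathfrak g$ is simple. So Lemma 7 gives a point $y$ at distance $R$ from $x$ with
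$$f_y(V)\ge f_x(V)+cR-C\ge\psi(x)+1$$
for every critical $V$. Every other nonzero $V$ has $f_y(V)\ge\psi(x)+\kappa R$, by the Lipschitz bound. Thus $\psi(y)\ge\psi(x)+1$, contradicting the choice of $x$.

Hence $\mathfrak g_F$ is critical, and
$$\tfrac12\log\operatorname{Nm}\mathfrak d\le(An^2+3\kappa)R\le C\log k.$$
∎

## 8. Proof of Theorem A

If $\dim X=2$, a $k$-generated lattice has covolume at most $Ck$, by Gauss–Bonnet and the classical formula for the rank of a Fuchsian group. The bounds on the field then follow from Borel's volume formula; see [BGLS]. So assume $\dim X\ge3$.

Let $\mathbf G$ be the simply connected $F$-group with Lie algebra $\mathfrak g_F$, and write $q_v$ for the size of the residue field at $v$. For every finite place $v$ we choose a parahoric subgroup $P_v<\mathbf G(F_v)$ normalized by $\Gamma$.

- If $v\nmid\mathfrak d$, then $L_v$ is self-dual. By (9) it is a Lie algebra over $\mathcal O_v$ with perfect Killing form. By [Va, Theorem 1.2], such a Lie algebra comes from an adjoint semisimple group scheme over $\mathcal O_v$, and its automorphisms come from automorphisms of that scheme. The integral points of the simply connected cover form a hyperspecial subgroup $P_v$ normalized by $\Gamma$.
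- If $v\mid\mathfrak d$, the bounded group $\Gamma$ fixes a point of the Bruhat–Tits building. Let $P_v$ be the stabilizer of this point in $\mathbf G(F_v)$.

Let $\Lambda$ be the image in $G$ of the principal arithmetic group $\mathbf G(F)\cap\prod_vP_v$. The lattice $\Gamma$ normalizes $\Lambda$ and is commensurable with it. So $\Gamma\Lambda$ is a lattice containing $\Gamma$, and it suffices to bound the covolume of $\Lambda$.

Write $\mathbf G=\operatorname{Res}_{F'/F}\mathbf G'$ with $\mathbf G'$ absolutely almost simple. Here $F'$ is the original trace field, and $[F':F]\le2$. Prasad's volume formula [Pr, Theorem 3.7], with Tamagawa number 1, gives
$$\operatorname{covol}\Lambda\le C^D\,\Delta_\ell^{\,C}\prod_we_w .$$
The product is over the finite places of $F'$. Each local factor satisfies $e_w\le q_w^{n}$, and $e_w\le(1-q_w^{-2})^{-n}$ when the parahoric is hyperspecial.

The field $\ell\supset F'$ is the extension attached to the quasi-split inner form of $\mathbf G'$, and $[\ell:F]\le3$. It is unramified over $F$ outside $\mathfrak d$, since at those places $\mathbf G$ splits over an unramified extension. The standard bound for the different now gives
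$$\Delta_\ell\le C^D\Delta_F^3\prod_{v\mid\mathfrak d}q_v^2 .$$
The hyperspecial factors contribute at most $\zeta(2)^{2nD}$. Altogether,
$$\operatorname{covol}\Lambda\le\big(2^D\,\Delta_F\operatorname{Nm}\mathfrak d\big)^C .$$

By Lemma 9 and Propositions 11 and 13, this is at most $k^C$. The same results give $[F':\mathbb Q]\le2D\le C\log k$ and $\Delta_{F'}\le\Delta_\ell\le k^C$. ∎
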